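\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\NN}{\mathcal N}
\newcommand{\WW}{\mathcal W}
\newcommand{\Q}{\mathbf Q}
\newcommand{\KR}{K_{\mathbf R}}
\newcommand{\N}{\mathrm N}
\newcommand{\E}{\mathbf E}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\eps}{\epsilon}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gE}{\mathfrak e}
\newcommand{\gf}{\mathfrak f}
\newcommand{\gG}{\mathfrak g}
\newcommand{\gl}{\mathfrak l}
\newcommand{\gm}{\mathfrak m}
\newcommand{\gn}{\mathfrak n}
\newcommand{\gp}{\mathfrak p}
\newcommand{\gq}{\mathfrak q}
\newcommand{\leg}[2]{\Bigl(\frac{#1}{#2}\Bigr)}
\newcommand{\qed}{\hfill$\Box$\medskip}
\begin{document}

\begin{center}
{\Large\bf In every number field, every large sum of cubes\\[.5ex]
is the sum of six cubes}\\[2ex]
Claude. Autonomous unpublished manuscript
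\end{center}

\begin{quote}
{\bf Abstract.} Let $K$ be a number field. We prove that a totally positive
integer $\nu$ of $K$ that has large norm $\N\nu$, and lies in the additive
group generated by the cubes, is the sum of at most six totally positive
cubes. The previous bound was eight, or seven for $K=\Q$. If $K$ has a real
place and $\nu$ is not a cube, we find $(\N\nu)^{1/3-\delta}$
representations in which one cube is smaller than $\nu$ by a factor
$\exp((\log\N\nu)^{1-\delta})$.
\end{quote}

\section{Introduction}

Linnik \cite{Li} proved that all large integers are sums of seven nonnegative
cubes, and Watson \cite{Wa} found the short argument on which later explicit
work rests. That work ended with a complete list of exceptions. Boklan and
Elkies \cite{BE} treated the multiples of $4$, Elkies \cite{El} the other even
numbers, and Siksek \cite{Sik} the odd ones: seven cubes suffice for every
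integer above $454$. The tables suggest more. Jacobi observed that six cubes
seem to suffice above $8042$, and four are expected to suffice eventually; see
the introduction of \cite{Sik}.

Siegel \cite{Sie} extended Waring's problem to a number field $K$ with ring of
integers $\OO$. A sum of cubes must lie in the additive group $\mathcal J$
generated by the cubes of $\OO$, which can be smaller than $\OO$. Davidson
\cite[Theorem 9.10]{Da} recently showed that eight totally positive cubes
represent every totally positive $\nu\in\mathcal J$ of large norm. He obtains
seven on assuming an optimal bound for the sixth moment of the cubic Weyl sum.

We lower both the seven over $\Q$ and the eight over $K$ to six. Write $\N$
for the absolute norm.

\medskip\noindent
{\bf Theorem.} {\em Let $K$ be a number field. Every totally positive
$\nu\in\mathcal J$ of sufficiently large norm is the sum of at most six cubes
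of totally positive elements of $\OO$.

More precisely, suppose that $K$ has a real place, that $0<\delta<1$, that
$\nu$ is not a cube, and that $\N\nu$ is large in terms of $K$ and $\delta$.
Then $\nu=x_1^3+\dots+x_6^3$ has at least $(\N\nu)^{1/3-\delta}$ solutions in
totally positive $x_i\in\OO$ such that, for every embedding $\sigma$ of $K$,
\[
 |\sigma x_6|\le|\sigma\nu|^{1/3}\exp\bigl(-(\log\N\nu)^{1-\delta}\bigr).
\]}

For totally real $K$ this gives $G_K(3)\le6$, and positivity bounds every
conjugate of every $x_i$. At complex places we do not bound all the roots, as
\cite{Da} does. For $K=\Q$, only finitely many of the integers covered by
\cite{El} and \cite{Sik} need a seventh cube. We do not reach five cubes, and
our threshold is far too large to settle Jacobi's bound $8042$.

The proof starts as in \cite{Wa,El}. One cube $x^3$ is chosen congruent to
$\nu$ modulo a product $y$ of primes at which every residue is a cube, and
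other cubes are taken in pairs. Seven cubes allow three pairs and lead to a
ternary quadratic form. We use two pairs, so the form is binary and represents
few numbers. Three ingredients make up for this.

$\bullet$ A variant of Mahler's identity \cite{Ma} attaches to a {\em single}
number $m$ a large family of binary forms, any one of which will do. One of
them represents $m$ over $K$ unless $m$ has a divisor in a thin set. We prove
this with the large sieve, in the manner of Linnik's theorem on least
nonresidues.

$\bullet$ A random multiplier $s$ clears the denominators for all these forms
at once. The argument is that of Erd\H os and R\'enyi \cite{ER} on random
generators of a group.

$\bullet$ The multiplier costs a congruence, so $x$ must be much smaller than
its modulus. We show that cube roots of $\nu$ to random smooth moduli are
equidistributed at very small scales. The use of many moduli together, and the
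observation that failure forces $\nu$ to be a cube, go back to the computation
in \cite{Sik}.

Section 2 reduces the problem to a norm equation. Section 3 constructs the
forms and $s$. Section 4 gives conditions on $m$ under which the equation is
soluble, and Section 5 finds $x$ and $y$ that meet them.

\section{From $\nu$ to $m$}

Let $n=[K:\Q]$ and $\KR=K\otimes\mathbf R$. For $\alpha\in\KR$ let $|\alpha|$
be the largest absolute value of its real and complex coordinates. Implied
constants depend on $K$ and $\delta$, and $o(1)$ refers to $\N\nu\to\infty$.
Fix an odd squarefree multiple $\lambda$ of $105$ such that the set $S$ of
prime ideals dividing $2\lambda$ generates the class group.

\medskip\noindent
{\bf Lemma 1.} {\em For $\nu\in\mathcal J$ and $\gp\in S$ there are
$x_\gp,y_\gp\in\OO_\gp$ with $\ord_\gp y_\gp\ll1$,
$18y_\gp/\lambda^4\in\OO_\gp$, and
$\nu=x_\gp^3+y_\gp^3+108y_\gp/\lambda^4$.}

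\medskip\noindent
{\em Proof\/}: Suppose $\gp\mid2$, with residue field of size $q$. Then
$\nu\equiv x^3+y^3\bmod\gp$ has a solution with $x\not\equiv0$. This is clear
if every residue is a cube, or if $\nu\equiv0$. If $q=4$ then $\nu\in\mathcal J$
forces $\nu\equiv0$ or $1$. Otherwise $q\ge16$, and the projective curve has at
least $q+1-2\sqrt q\ge9$ points, of which at most six are at infinity or have
$x\equiv0$. Lift $y$ to $y_\gp$ with $\ord_\gp y_\gp\le1$, and find $x_\gp$ by
Hensel's lemma.

Suppose $\gp\mid\lambda$. A sum of cubes is a cube mod $3$, so $\nu-x^3=3c$ for
some $x,c\in\OO_\gp$. The third difference of $(x+3i)^3$ in $i$ is $162$. So
after adding $0$, $3$, $6$ or $9$ to $x$ we have $\ord_\gp c\ll1$. With
$y_\gp=\lambda^4r/18$, the equation becomes
$2r+\lambda^{12}r^3/(3\cdot18^3)=c$. The coefficient of $r^3$ lies in $\gp$,
so there is a solution with $\ord_\gp r=\ord_\gp c$.\qed

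In particular $\nu=x^3+y^3+6c$ for some $x,y,c\in\OO$. Since
$6c=(c+1)^3+(c-1)^3+2(-c)^3$, the theorem holds when $K$ has no real place.
From now on $K$ has a real place and $\nu$ is not a cube. Put $L=\log\N\nu$.
After multiplying $\nu$ by the cube of a totally positive unit, we may assume
that all its conjugates have size $\asymp e^{L/n}$.

For $x,y\in\OO$ with $y\neq0$ put
\[
 M=\nu-x^3-y^3,\qquad m_0=\frac{\lambda^4M}{108y}.
\]
By Lemma 1 there is a power $f>1$ of $2\lambda$, depending only on $K$, such that
\begin{equation}\label{eq:local}
 x\equiv x_\gp,\quad y\equiv y_\gp\pmod{f\OO_\gp}\qquad(\gp\in S)
\end{equation}
implies that $\ord_\gp y=\ord_\gp y_\gp$ and that $m_0$ is the square of a unit
of $\OO_\gp$, for all $\gp\in S$.

Mahler's identity, with its coefficients adjusted, is
\[
 2u^3+2v^3+w^3=1,\qquad u=18t^4,\quad v=3t-18t^4,\quad w=1-18t^3.
\]
It gives
\begin{multline}\label{eq:six}
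 (yu+z_1)^3+(yu-z_1)^3+(yv+z_2)^3+(yv-z_2)^3+(yw)^3+x^3\\
 =x^3+y^3+6y(uz_1^2+vz_2^2).
\end{multline}
Take $t=a/(\lambda b)$, where $a,b\in\OO$ are coprime to each other and to $S$,
and the real conjugates of $a/b$ lie in $[1/2,2]$. Put
\[
 F=\tfrac13\lambda^3b^3-2a^3,\qquad D=2aF.
\]
Then $F$ is prime to $ab$ and to $S$, and $D$ is totally positive. If
(\ref{eq:local}) holds and $b^4\mid y$, then $yu,yv,yw\in\OO$. Since
$v/u=F/(2a^3)$, the choice $z_1=X$, $z_2=2a^2Y$ makes (\ref{eq:six}) equal to
$\nu$ exactly when $X^2+DY^2=m_0b^4/a^4$. At each real place we have
$v>u>\lambda^{-4}$ and $w>0$. Hence all six roots in (\ref{eq:six}) are totally
positive if
\begin{equation}\label{eq:real}
 x>0,\quad y>0,\quad 0<M<6\lambda^{-12}y^3\qquad\text{at each real place.}
\end{equation}
We shall arrange that $m_0=m(\Pi s)^2$ with $m,\Pi,s\in\OO$ and $a^2\mid\Pi$.
It is then enough to solve
\begin{equation}\label{eq:norm}
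 X^2+DY^2=ms^2,\qquad X,Y\in\OO,
\end{equation}
and multiply $X,Y$ by $\Pi b^2/a^2$. The point is that $m$ does not depend on
$a$ and $b$.

We use three standard results. Let $\OO^\vee$ be the inverse different, let
$\|\alpha\|$ be the distance from $\alpha\in\KR$ to $\OO^\vee$, and put
$e(\alpha)=\exp(2\pi i\operatorname{Tr}\alpha)$.

\smallskip
(A) {\em The large sieve} \cite{Hu}. Let $c_\alpha$ be supported on the
$\alpha\in\OO$ with $|\alpha|^n\le U$, where $U\ge1$. If
$\|\theta_i-\theta_j\|\ge\Delta$ for $i\ne j$, then
\begin{align}
 \sum_i\Bigl|\sum_\alpha c_\alpha e(\alpha\theta_i)\Bigr|^2
 &\ll(U+\Delta^{-n})\sum|c_\alpha|^2,\label{eq:LS1}\\
 \sum_{\N\gq\le Q}\ \sideset{}{^*}\sum_{\chi\bmod\gq}
 \Bigl|\sum_\alpha c_\alpha\chi(\alpha)\Bigr|^2
 &\ll(U+Q^2)\sum|c_\alpha|^2,\label{eq:LS2}
\end{align}
where $\chi$ runs over the primitive characters of $(\OO/\gq)^\times$.

\smallskip
(B) {\em Hecke's theorem} \cite{He,Mi}. Fix an ideal $\ga$, an element
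$\alpha_0\in\ga$ with $\alpha_0\ga^{-1}$ prime to $f$, and a nonempty open set
$B\subset\KR^\times$. For large real $U$ there are $\gg U^n/\log U$ elements
$\alpha\in UB$ with $\alpha\equiv\alpha_0\bmod f\ga$ and $\alpha\ga^{-1}$ prime.

\smallskip
(C) {\em Zeros and primes} \cite[Theorems 5.13 and 5.35]{IK}, \cite{We}.
Consider Hecke characters $\psi$ of finite order, over fields of bounded degree,
with the discriminant and the norm of the conductor at most $C$. There is a
constant $c>0$, depending only on the degree, such that $L(s,\psi)$ can have a
real zero above $1-c/\log C$ only if $\psi$ is real. Over a given field this
happens for at most one primitive $\psi$. If there is no such zero, then
\[
 \sum_{U<\N\mathfrak P\le2U}\psi(\mathfrak P)
 =(1_{\psi=1}+o(1))\frac U{\log U}
 \qquad\text{as }\frac{\log U}{(\log C)^2}\to\infty .
\]

Our parameters are
\[
 \beta=\min(\delta/2,10^{-5}),\qquad \eps=\frac\beta{n+5},\qquad
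 W=L^{1/\beta},\qquad V=\exp(L^{1-\eps/2}),
\]
and an odd integer $k\sim L^\eps$. Call a prime ideal {\em admissible} if it
does not divide $2\lambda\nu$ and its norm is $2\bmod3$. Every unit has a unique
cube root modulo any power of such a prime. Call an ideal {\em rough} if all its
prime factors have norm greater than $W$.

Fix a small open ball $B_0\subset\KR^\times$ on which $|\alpha|\le1$ and exactly
one real coordinate is negative. We take it so small that no unit other than $1$
is a ratio of two of its points. A prime element $p\equiv1\bmod f$ in a dilate
of $B_0$ has $\N p=-\N_{K/\Q}\,p\equiv2\bmod3$. So it is admissible unless it
divides $\nu$, and only $O(L)$ primes do that.

\section{The choice of $D$ and $s$}

By (C), at most one real primitive character of $K$ with conductor of norm at
most $L^{10k}$ has a zero above $1-c/(k\log L)$, for a suitable $c>0$. If it
exists, let $\gq^*$ be the part of its conductor prime to $S$. This ideal is
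squarefree, and $\N\gq^*\to\infty$ because a fixed $L$-function does not vanish
near $1$. Thus $\lambda^3/6\not\equiv1\bmod\gq^*$. By orthogonality there is a
character $\chi^*$ mod $\gq^*$ with $\operatorname{Re}\chi^*(\lambda^3/6)\le0$.
If there is no such zero, ignore the conditions involving $\gq^*$ and $\chi^*$.

By (B) there are $\gg L^{1+\eps}/\log L$ admissible prime elements
$p\equiv1\bmod f$ in $L^{(1+\eps)/n}B_0$ that do not divide $\gq^*$. Sorting
them into $O(k^{n+1})$ cells, we find a set $\QQ$ of them such that
\[
 |p/p'-1|\le\frac1{2k},\qquad|\arg\chi^*(p/p')|\le\frac1{3k}\qquad(p,p'\in\QQ),
\]
and $\QQ$ is a disjoint union of three sets $\QQ_i$ of size
$\lceil L^{1-(n+2)\eps}\rceil$. Let $P\asymp L^{1+\eps}$ be the norm of one
element of $\QQ$, and put
\[
 H=P^k,\qquad R=H^{2+9\beta},\qquad \Pi=\prod_{p\in\QQ}p^{2k}.
\]
A product of $i\le k$ elements of $\QQ$ has norm $\asymp P^i$, and
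$k/|\QQ_j|\le P^{\beta-1}$ for $j=1,2,3$.

We take $a$ and $b$ to be products of $k$ elements of $\QQ_1$ and $\QQ_2$
respectively, with repetition allowed. They meet the requirements of Section 2,
and $a^2$ and $b^2$ divide $\Pi$. Also $|\arg\chi^*(a^3/b^3)|\le1<\pi/2$, so
\begin{equation}\label{eq:avoid}
 \gq^*\nmid D.
\end{equation}
The values of $F$ are too sparse for the large sieve: there are about $H^2$ of
them, of norm about $H^3$. We therefore divide out a product $d$ of
$k_1=\lfloor(1-8\beta)k\rfloor$ distinct elements of $\QQ_3$.

\medskip\noindent
{\bf Lemma 2.} {\em There is an ideal $\gn_0$ of norm at most $H^\beta$, with no
prime factor of norm greater than $W$, and a set $\NN$ of at least
$R^{1-7\beta}$ rough ideals of norm at most $R$, such that each $\gn\in\NN$
satisfies $(F)=d\,\gn_0\gn$ for some triple $(a,b,d)$.}

\medskip\noindent
{\em Proof\/}: Choose $d$ and the factors of $a$ and $b$ uniformly and
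independently. For a primitive character $\chi$ put
\[
 \varpi(\chi)=\max_{j=1,2}\bigl(|\E_{p\in\QQ_j}\chi(p)|+P^{-3/4}\bigr)^{2k}.
\]
An ideal of norm at most $H$ has at most $2k$ prime factors in $\QQ$. So if
$\chi$ induces $\chi'$ modulo such an ideal, then
$|\E\chi'(a)\,\E\chi'(b)|\le\varpi(\chi)$.

For $0\le\rho\le1$ and $0\le i\le k$ we have
$(\rho+P^{-3/4})^{2k}\le8\rho^{2i}+H^{-1}$, as one sees by comparing $\rho$ with
$kP^{-3/4}$. A product $\alpha$ of $i$ random elements of $\QQ_j$ satisfies
$|\alpha|^n\le P^{(1+\beta)i}$, and takes each value with probability at most
$i!/|\QQ_j|^i\le P^{(\beta-1)i}$. Hence (\ref{eq:LS2}) gives
\[
 \sum_{\N\gq\le Q}\ \sideset{}{^*}\sum_{\chi\bmod\gq}\varpi(\chi)
 \ll(Q^2+P^{(1+\beta)i})P^{(\beta-1)i}.
\]
Take $i=\min(k,\lceil2\log Q/\log P\rceil)$. The right side is then
$\ll P^{2\beta}Q^{4\beta}+Q^2H^{\beta-1}$, which is
$\ll P^{2\beta}Q^{1-5\beta}$ for $Q\le H^{1-6\beta}$. Dyadic summation yields
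\begin{equation}\label{eq:BV}
 \sum_{Q_0\le\N\gq\le H^{1-6\beta}}\N\gq^{2\beta-1}
 \sideset{}{^*}\sum_{\chi\bmod\gq}\varpi(\chi)\ll P^{2\beta}Q_0^{-3\beta}
 \qquad(Q_0\ge1).
\end{equation}

Now $d\mid F$ says that $a/b$ is the unique cube root of $\lambda^3/6$ mod $d$.
Detect this with characters. A nonprincipal character has conductor $\gq$ of
norm $\gg P$, and $\Pr(\gq\mid d)\ll\N\gq^{\beta-1}$. So (\ref{eq:BV}) gives
\begin{equation}\label{eq:main}
 \E\bigl[\varphi(d)1_{d\mid F}\bigr]=1+O(P^{-\beta}).
\end{equation}

Next consider the triples for which the part of $F/d$ composed of primes of norm
at most $W$ has norm greater than $H^\beta$. That part has a divisor $\gf$,
prime to $S$, with $H^\beta<\N\gf\le WH^\beta$. Then
$\N(\gf d)\le H^{1-6\beta}$, and $\lambda^3/6$ has at most $3^{\omega(\gf)}$
cube roots mod $\gf d$. These triples therefore contribute to (\ref{eq:main}) at
most
\[
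 \E\sum_\gf\frac{3^{\omega(\gf)}}{\varphi(\gf)}
 \sum_{\gq\mid\gf d}\ \sideset{}{^*}\sum_{\chi\bmod\gq}\varpi(\chi).
\]
Write $\gq=\gq_1\gq_2$ with $\gq_1\mid d$ and $\gq_2\mid\gf$. Insert the factor
$(\N\gf/H^\beta)^\tau\ge1$, where $\tau=1/\log W$, and bound the sum over
$\gf/\gq_2$ by an Euler product. The coefficient of $\varpi(\chi)$ is then
\[
 \ll H^{-\beta\tau}(\log W)^{O(1)}\sum_{\gq_1\gq_2=\gq}\N\gq^{\beta-1}
 \ll H^{-\beta\tau}(\log W)^{O(1)}\N\gq^{2\beta-1}.
\]
Since $\tau\log H\gg L^\eps$, the contribution is $o(1)$ by (\ref{eq:BV}).

A single triple contributes
$\ll P^{k_1}P^{(\beta-1)(k_1+2k)}\le H^{3\beta-2}$ to (\ref{eq:main}). So
$\gg H^{2-3\beta}$ triples with $d\mid F$ remain, and they satisfy
$H^{2+8\beta}\ll\N(F/d)\le R$. Given the ideal $(F/d)$, there are $H^{o(1)}$
possible residues of $a/b$ modulo it. Two pairs with the same residue have
$ab'=a'b$, because $\N(ab'-a'b)\ll H^2$, and so they coincide. We thus obtain
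$H^{2-3\beta-o(1)}$ distinct ideals $(F/d)$. Their parts composed of primes of
norm at most $W$ take $O(H^\beta)$ values. The most frequent value $\gn_0$ occurs
at least $H^{2-5\beta}\ge R^{1-7\beta}$ times.\qed

For each $\gn\in\NN$ fix one such triple, and write $D_\gn$ for its $D$. We say
that $m$ is a {\em square at} $\gp$ if it is the square of a unit of $\OO_\gp$.

\medskip\noindent
{\bf Lemma 3.} {\em There is a nonzero $s\in\OO$ with $|s|\le\exp(L^{6\eps})$,
whose prime factors are admissible and of norm at most $V$, with the following
property. Let $\gn\in\NN$ and $D=D_\gn$. Suppose that $m\in\OO$ is totally
positive, is a square at every prime dividing $D$, and satisfies $(-D/\gp)=1$
whenever $\ord_\gp m$ is odd. Then (\ref{eq:norm}) is soluble.}

\medskip\noindent
{\em Proof\/}: Let $E=K(\sqrt{-D})$, with conjugation over $K$ denoted by a bar.
Let $\Gamma$ be the ray class group of $E$ mod $2D$, divided by the classes of
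ideals of $K$. Then $|\Gamma|\le H^{O(1)}$. We first choose $s$ so that, for all
$\gn$, each class of $\Gamma$ contains a divisor of $s$.

Let $\chi$ be the character of $E(\sqrt{-3})/E$, so that $\chi(\mathfrak P)=-1$
exactly when $\N\mathfrak P\equiv2\bmod3$. As $k$ is odd, $E/K$ is ramified at
some prime dividing $a$. Thus $E\ne K(\sqrt{-3})$ and $\chi\ne1$. Let $\xi\ne1$
be a character of $\Gamma$, and note that
$\xi(\bar{\mathfrak P})=\overline{\xi(\mathfrak P)}$.

Any real character among $1,\chi,\xi,\chi\xi$ is invariant under conjugation.
Its class field is therefore abelian over $K$, of degree $2$ or $4$. So its
$L$-function is a product of two Hecke $L$-functions over $K$, whose conductors
have norm $\ll\N D$ and are supported on $6D$. By (\ref{eq:avoid}), neither
belongs to the character singled out at the start of this section. Hence the
estimate in (C) applies to all four characters with $U=\exp(L^{3\eps})$, and
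\[
 \sum_{U<\N\mathfrak P\le2U}(1-\chi(\mathfrak P))
 (1-\operatorname{Re}\xi(\mathfrak P))\ge(1-o(1))\frac U{\log U}.
\]

Choose $\gp$ at random from the $(\frac12+o(1))U/\log U$ admissible primes of
$K$ with norm in $(U,2U]$. Let $[\gp]\in\Gamma$ be the class of a prime above
$\gp$ if $\gp$ splits, and the identity otherwise. The last inequality gives
$\E(1-\operatorname{Re}\xi[\gp])\ge\frac12-o(1)$, so
$\E|(1+\xi[\gp])/2|^2\le4/5$.

Take $r=\lceil L^{2\eps}\rceil$ independent primes $\gp_i$. The proportion of
subsets of $\{1,\dots,r\}$ whose classes multiply to a given $C\in\Gamma$ is
\[
 \frac1{|\Gamma|}\sum_\xi\overline{\xi(C)}\prod_{i=1}^r\frac{1+\xi[\gp_i]}2 .
\]
It is positive unless the product has modulus at least $1/|\Gamma|$ for some
$\xi\ne1$. The probability that this happens for some $\gn$ and $\xi$ is at most
$H^{O(1)}(4/5)^r<1$. Fix primes for which it does not happen. Let $s$ generate
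$(\prod\gp_i)^{h_K}$, where $h_K$ is the class number, with $|s|^n\ll\N s$.

Now let $m$ be as stated. It is everywhere a local norm from $E$, so
$m=\zeta_1\bar\zeta_1$ for some $\zeta_1\in E$, by Hasse's norm theorem. At each
$\gp\mid D$ the element $\zeta_1/\sqrt m$ has norm $1$, so it equals
$\eta_\gp/\bar\eta_\gp$ for some local $\eta_\gp$. Approximate all the $\eta_\gp$
by one element of $E$ and modify $\zeta_1$ accordingly. We may then assume that
$\zeta_1$ is multiplicatively congruent mod $2D$ to some $\rho\in\OO$ prime to $D$.

The hypothesis on $m$ gives an integral ideal $\mathfrak M$ with
$\mathfrak M\bar{\mathfrak M}=(m)$. Hence
$(\zeta_1)=\mathfrak M\mathfrak A/\bar{\mathfrak A}$ with $\mathfrak A$ prime to
$D$. Write $\mathfrak A=\eta\ga\mathfrak B$, where $\eta\equiv1\bmod2D$, the
ideal $\ga$ comes from $K$, and $\mathfrak B\mid s$. Then
$\zeta=s\zeta_1\bar\eta/\eta$ generates the integral ideal
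$\mathfrak M\mathfrak B(s/\bar{\mathfrak B})$. It satisfies
$\zeta\bar\zeta=ms^2$ and $\zeta\equiv s\rho\bmod2D$. Since
$2D\OO_E\subset\OO[\sqrt{-D}]$, we have $\zeta=X+Y\sqrt{-D}$ with
$X,Y\in\OO$.\qed

\section{The conditions on $m$}

Let $S'$ consist of $S$, the primes of $\QQ$, and the primes dividing $\gn_0$.
Then $|S'|\le L^{1-2\eps}$, and $D_\gn\gn^{-1}$ is supported on $S'$.

\medskip\noindent
{\bf Lemma 4.} {\em There is a set of ``exceptional'' ideals $\gE\ne\OO$, of
norm at most $e^L$ and with no prime factor of norm at most $V$, that has the
following properties.

{\rm(i)} For $Q\ge V$, at most $\exp(L^{1-\eps})Q^{1/200}$ of them have norm in
$(Q,2Q]$.

{\rm(ii)} Let $m\in\OO$ be totally positive, with $\N m\le e^L$. Suppose that
$m$ has no exceptional divisor and no prime factor of norm at most $V$, and is a
square at every prime of $S'$. Suppose also that, for at least $R^{1-8\beta}$
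ideals $\gn\in\NN$, it is a square at every prime dividing $\gn$. Then $m$
satisfies the hypotheses of Lemma 3 for some $\gn$.}

\medskip\noindent
{\em Proof\/}: For each rough ideal $\gf$ choose $\alpha_\gf\in\gf$ with
$\alpha_\gf\gf^{-1}$ supported on $S$ and $|\alpha_\gf|^n\ll\N\gf$. Let $\sigma$
be one of the at most $2^{|S'|+n}$ homomorphisms from the group of $S'$-units to
$\{\pm1\}$. Put
\[
 c_\sigma(\gf,\gf')=\mu^2(\gf)\,
 \sigma\bigl(-D_{\gf\gf'}/(\alpha_\gf\alpha_{\gf'})\bigr)
 \quad\text{if }\gf\gf'\in\NN,
\]
and $c_\sigma(\gf,\gf')=0$ otherwise. Consider a squarefree $\gE\ne\OO$ of norm
at most $e^L$ with no prime factor of norm at most $V$. Call it exceptional if,
for some $\sigma$ and some $\gG$ with $\N\gG\le\sqrt R$, one of
\begin{equation}\label{eq:tests}
 \sum_\gf c_\sigma(\gf,\gG)\leg{\alpha_\gf}\gE,\qquad
 \sum_{\N\gf>\sqrt R}c_\sigma(\gG,\gf)\leg{\alpha_\gf}\gE
\end{equation}
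exceeds $R^{1-9\beta}/\N\gG$ in absolute value.

For (i), fix $\sigma$, $\gG$ and one of the two sums. It runs over rough ideals
of norm at most $U=R/\N\gG\ge\sqrt R$, and the threshold is at least
$U^{1-18\beta}$. Raise the sum to the power
$h=\lceil2\log(2Q)/\log U\rceil$; we may assume $Q\le e^L$, so $h\le L$. A rough
ideal of norm at most $U^h$ has at most $h\log U/\log W$ prime factors, counted
with multiplicity. It therefore has at most
$h^{h\log U/\log W}\le U^{\beta h}$ ordered factorizations into $h$ ideals. The
characters $(\cdot/\gE)$ are primitive. So by (\ref{eq:LS2}), the number of
$\gE$ with $\N\gE\le2Q$ for which the threshold is exceeded is at most
\[
 \frac{O(U)^{2h}\,U^{\beta h}}{U^{2h(1-18\beta)}}
 \le U^{38\beta h}\le(4Q^2R)^{38\beta}\le Q^{1/200}.
\]
There are fewer than $\exp(L^{1-\eps})$ sums to consider, which proves (i).

For (ii), let $\gm$ be the product of the primes at which $m$ has odd order. It
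suffices to show that
\[
 \sum_{\gn\in\NN}\ \prod_{\gl\mid\gn}\Bigl(1+\leg m\gl\Bigr)
 \prod_{\gp\mid\gm}\Bigl(1+\leg{-D_\gn}\gp\Bigr)
 =\sum_{\gE\mid\gm}\Sigma_\gE
\]
is positive, where
\[
 \Sigma_\gE=\sum_{\gn\in\NN}\leg{-D_\gn}\gE\sum_{\gf\mid\gn}\mu^2(\gf)\leg m\gf .
\]
By hypothesis $\Sigma_\OO\ge R^{1-8\beta}$. If the inner sum is nonzero, then
$m$ is a square at every prime dividing $D_\gn$, and the product formula for
Hilbert symbols gives $(-D_\gn/\gm)=1$. Hence $\Sigma_\gm=\Sigma_\OO$.

Now let $\gm=\gE\gE'$ with neither factor trivial. The product formula also
gives $(m/\gf)=(\alpha_\gf/\gm)$. With $\sigma=(\cdot/\gE)$ we obtain
\[
 \Sigma_\gE=\sum_{\gf,\gf'}c_\sigma(\gf,\gf')
 \leg{\alpha_\gf}{\gE'}\leg{\alpha_{\gf'}}\gE .
\]
For $\N\gf'\le\sqrt R$, sum first over $\gf$ and use that $\gE'$ is not
exceptional. In the other terms $\N\gf<\sqrt R$; there we sum first over $\gf'$
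and use that $\gE$ is not exceptional. Thus
$\Sigma_\gE\ll R^{1-9\beta}\log R$. Finally, $\gm$ has at most
$L/\log V=L^{\eps/2}$ prime factors, and so has $R^{o(1)}$ divisors. The term
$\Sigma_\OO$ dominates.\qed

\section{The existence of $x$ and $y$}

Put $g=(\Pi s)^2$ and $G=fg$, so that $\log|G|\le L^{1-2\eps+o(1)}$. By (B) and
the pigeonhole principle, there is a set $\PP$ of at least $W^nL^{-2n-1}$
admissible prime elements $p\equiv1\bmod f$ in $WB_0$, any two of which satisfy
$|p/p'-1|\le L^{-2}$. Note that
\begin{equation}\label{eq:pool}
 |p|\le W\quad(p\in\PP),\qquad L^2/|\PP|\le W^{-n(1-5\beta)}.
\end{equation}
We take
\[
 y=\gamma\,g\,p_1\cdots p_\kappa,
\]
with the $p_i$ independent and uniform in $\PP$. The number $\kappa$ and the
element $\gamma$ are fixed as follows.

Let $\ga=\prod_{\gp\in S}\gp^{\ord_\gp y_\gp}$. We require that
$\gamma g\equiv y_\gp\bmod f\ga\OO_\gp$ for $\gp\in S$, and that $\gamma\ga^{-1}$
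be an admissible prime. The congruence determines $\N_{K/\Q}\gamma/\N\ga$ mod $3$.
So $\N(\gamma\ga^{-1})\equiv2\bmod3$ holds either when $\gamma$ is totally
positive or when it has the signs of $B_0$. Take $\kappa$ even in the first case
and odd in the second. Fix $p_*\in\PP$ and a cube root $\nu^{1/3}\in\KR$, and
choose $\kappa$ of this parity so that $\gamma_0=\nu^{1/3}/(gp_*^\kappa)$ has
norm between $W^n$ and $W^{3n}$. Then $W^{n\kappa}=e^{L/3+o(L)}$ and
$\kappa\asymp L/\log L$.

A totally positive unit congruent to $1\bmod f\ga$ moves $\gamma_0$ into a dilate
of a fixed compact subset of $\KR^\times$. Thus (B), applied to finitely many
sets and classes, supplies $\gamma$ with $\gamma/\gamma_0$ in any fixed small
totally positive open set. Since $p_1\cdots p_\kappa/p_*^\kappa=1+o(1)$, we can
ensure that for every choice of the $p_i$, all coordinates of $y^3/\nu$ have size
$\asymp1$ and the real ones lie in $(1-\lambda^{-12},1-\frac12\lambda^{-12})$.
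All prime factors of $y$ have norm at most $V$, and $b^4\mid y$ for every $b$ of
Section 3.

Fix $T\in\OO$ with $T\equiv x_\gp\bmod f\OO_\gp$ for $\gp\in S$, and with
$T^3\equiv\nu$ modulo a sufficiently high power of each prime outside $S$ that
divides $\gamma g$ or lies in $\PP$. Put $\eta=\exp(-L^{1-\eps})$. Let $B$ be a
translate of $\eta$ times a fundamental parallelotope of $\OO$, consisting of
totally positive points of size $O(\eta)$. Let $\WW$ be the event that
\[
 T/(Gy)-j\in B\quad\text{for some }j\in\OO .
\]
On $\WW$ this $j$ is unique, and we put $x=T-Gyj$ and $m=m_0/g$. Then $x$ is
totally positive and
\begin{equation}\label{eq:small}
 |x/y|\le\exp(-\tfrac12L^{1-\eps}).
\end{equation}
So (\ref{eq:local}) and (\ref{eq:real}) hold. Moreover $m$ is totally positive,
is a square at each prime of $S$, and has norm at most $e^L$.

Let $\gl\notin S$ be prime. Expanding $x^3$ and using $g\mid y$, we see that $m$
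is integral at $\gl$, with
\begin{equation}\label{eq:mmod}
 m\equiv\frac{\lambda^4fT^2}{36}\,j\ \ (\gl\mid y),\qquad
 m\equiv\frac{\lambda^4\bigl(\nu-y^3-(T-Gyj)^3\bigr)}{108gy}\ \ (\gl\nmid y)
\end{equation}
modulo $\gl$. In particular $m\in\OO$, and $m\bmod\gl$ depends only on $j$ and
$y$ mod $\gl$.

\medskip\noindent
{\bf Lemma 5.} {\em Let $q\le\exp(L^{1-\eps/3})$ be a positive integer. If
$|\phi|\le1$ and $\phi(j,y)$ depends only on $j$ and $y$ mod $q$, then
\[
 \E\bigl[1_\WW\,\phi(j,y)\bigr]
 =\eta^n\,\E\Bigl[q^{-n}\sum_{j\in\OO/q}\phi(j,y)\Bigr]
 +O\bigl(\exp(-L^{1-\eps/4})\bigr).
\]}

\noindent
{\em Proof\/}: Put $J=\lfloor L^{1-\eps/4}\rfloor$ and $Z=W^J$. Condition on the
positions and values of those $p_i$ that divide $q$. The other $p_i$ are
independent and uniform in $\PP'=\{p\in\PP:p\nmid q\}$, which omits $O(L)$
elements of $\PP$. Their number $\kappa'$ is at least $\kappa/2$, except with
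the negligible probability $2^\kappa O(L/|\PP|)^{\kappa/2}$. Write $y=y_1y_2$,
where $y_2$ is the product of these $\kappa'$ primes.

The event that $\WW$ holds with $j\equiv j_0\bmod q$ says that $T/(qGy)$ lies in
the box $(j_0+B)/q$ of the torus $\KR/\OO$. Apply the
Erd\H os--Tur\'an--Koksma inequality \cite[Theorem 1.21]{DT} within each class of
$y_2$ mod $q$, and detect that class by characters. Since $q=Z^{o(1)}$, it is
enough to prove, for some fixed $c>0$, that
\begin{equation}\label{eq:weyl}
 \E\Bigl[\chi(y_2)\,e\Bigl(\frac{hT}{qGy}\Bigr)\Bigr]\ll Z^{-c}
\end{equation}
for each character $\chi$ of $(\OO/q)^\times$ and each $h\in\OO^\vee$ with
$0<|h|\le Z$.

Draw $\kappa'+J$ independent primes $p'_i$ from $\PP'$, and let
$y^*=y_1\prod p'_i$. For a uniformly random set $I$ of $J$ indices, put
$\pi_I=\prod_{i\in I}p'_i$. Then $y^*/\pi_I$ has the distribution of $y$. So the
left side of (\ref{eq:weyl}) has modulus at most $\E|\Phi(\theta)|$, where
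\[
 \Phi(\alpha)=\E_I\bigl[\bar\chi(\pi_I)e(\alpha\pi_I)\bigr],\qquad
 \theta=\frac{hT}{qGy^*}.
\]
Call $\alpha$ {\em minor} if $\|r\alpha\|>Z^{-1/2}$ for all nonzero $r\in\OO$
with $|r|\le Z^{1/10}$.

\smallskip
{\em The point $\theta$ is usually minor.} Write $y^*=y'\pi$, where $\pi$ is the
product of the last $\lfloor J/3\rfloor$ primes, and fix $y'$ and $r$. Let
$d_K$ be the discriminant of $K$. If $\|r\theta\|\le Z^{-1/2}$, there is a
$\rho\in\OO$ with
\[
 \rho\equiv d_KrhT\pmod{qGy^*},\qquad|\rho/(qGy')|\ll Z^{-1/6}.
\]
The inequality and the congruence mod $qGy'$ determine $\rho$ independently of
$\pi$. The congruence mod $\pi$ then shows that $\pi$ divides
$\rho^3-(d_Krh)^3\nu$. This number is nonzero because $\nu$ is not a cube. Its
norm is $e^{O(L)}$, so it has $O(L)$ prime factors. By (\ref{eq:pool}), $\pi$
divides it with probability at most $Z^{-3n/10}$. Summing over $r$, we see that
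$\theta$ fails to be minor with probability $O(Z^{-n/5})$.

\smallskip
{\em A bilinear estimate.} Fix a minor $\alpha$ and a nonzero $\pi_0\in\OO$ with
$|\pi_0|\le Z^{1/100}$. Let $\pi$ be a product of between $0.99J$ and $J$
independent primes from $\PP'$. We claim that
\begin{equation}\label{eq:bil}
 \bigl|\E\,\bar\chi(\pi)e(\alpha\pi_0\pi)\bigr|\le Z^{-1/30}.
\end{equation}
Split $\pi$ into halves $\pi_1,\pi_2$, with $|\pi_i|\le WZ^{1/2}$. By
(\ref{eq:pool}), the product of the largest point masses of $\pi_1$ and $\pi_2$
is at most $Z^{-0.985n}$. Divide the range of $\pi_1$ into $O(W^nZ^{0.41n})$
pieces of diameter at most $Z^{0.09}$. Within a piece, the points
$\alpha\pi_0\pi_1$ are $Z^{-1/2}$-separated. By Cauchy's inequality and
(\ref{eq:LS1}), the square of the left side of (\ref{eq:bil}) is
$\ll W^{2n}Z^{(0.91-0.985)n}$. This proves the claim.

\smallskip
{\em Moments of $\Phi$.} Since $\theta$ depends on the primes that define
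$\Phi$, we need a bound valid at all minor points together. Fix an integer
$\ell$ and a minor $\alpha$. Expand $|\Phi(\alpha)|^{2\ell}$ as an average over
sets $I_1,\dots,I_{2\ell}$. Call an index shared if it lies in at least two of
them, and call a set heavy if it has more than $J/100$ shared indices.

Draw the sets in turn, one index at a time. Each draw repeats an index of an
earlier set with conditional probability at most
$2\ell J/\kappa'\le L^{-\eps/5}$. If more than $\ell$ sets are heavy, there are
more than $\ell J/200$ repeats. This has probability at most
$2^{2\ell J}L^{-\eps\ell J/1000}$. In the other case, condition on the primes
with shared indices. The $2\ell$ factors become independent, and (\ref{eq:bil})
applies to at least $\ell$ of them. Hence
\[
 \E|\Phi(\alpha)|^{2\ell}\ll_\ell Z^{-c_1\ell},
\]
with $c_1>0$ independent of $\ell$.

Take a maximal $Z^{-2}$-separated set of minor points of $\KR/\OO^\vee$. It has
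$O(Z^{2n})$ elements, and $\Phi$ has Lipschitz constant $O(Z)$. Therefore
\[
 \E\sup_{\alpha\text{ minor}}|\Phi(\alpha)|\ll_\ell Z^{-1}+Z^{n/\ell-c_1/2}.
\]
Taking $\ell\ge4n/c_1$ proves (\ref{eq:weyl}).\qed

Lemma 5 does not reach divisors of $m$ as large as a power of $\N\nu$. For
those a weaker bound suffices. Its proof turns a congruence with small unknowns
into an equation, a device familiar from the work of H\aa stad and Coppersmith.

\medskip\noindent
{\bf Lemma 6.} {\em Suppose that $1<\N\gE\le e^L$ and that $\gE$ has no prime
factor of norm at most $V$. Then
$\Pr(\WW\text{ and }\gE\mid m)\le\N\gE^{-1/50}$.}

\medskip\noindent
{\em Proof\/}: Put $Q=\N\gE^{1/n}$, and let $i$ be maximal with
$W^i\le Q^{1/20}$. Then $i\le\kappa$. Write $y=y_1\pi$, where $\pi$ is the product
of the last $i$ primes, and fix $y_1$. Choose $x'\equiv T\bmod y_1$ with
$|x'/y_1|\ll1$, and put $\Theta(X)=(x'+y_1X)^3-\nu$. This polynomial is
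irreducible over $K$.

As $y_1$ is prime to $\gE$, we can find $\Psi=c_3X^3+\dots+c_0\in\OO[X]$ with
\[
 \Psi\equiv c_3y_1^{-3}\Theta\pmod\gE,\qquad
 |c_0|,\dots,|c_3|\ll Q^{3/4},\qquad c_3\ne0 .
\]
Indeed these are three linear congruences in four unknowns, so the pigeonhole
principle gives a nonzero solution of this size. If $c_3$ vanished, the other
coefficients would lie in $\gE$ and have norm less than $\N\gE$, so they would
vanish too.

Suppose that $\WW$ holds and $\gE\mid m$. Then $x=x'+y_1r$ with $r\in\OO$ and
$|r|\ll Q^{1/20}$, and $\gE$ divides $-M=\Theta(r)+y_1^3\pi^3$. So
$\Psi(r)+c_3\pi^3$ lies in $\gE$ and has size $O(Q^{9/10})$, which forces it to
be zero. Thus $\pi\mid\Psi(r)$. Also $\pi$ divides $\Theta(r)=x^3-\nu$, so $\pi$
divides the resultant of $\Psi$ and $\Theta$.

If the resultant were zero, we would have $\Psi=c_3y_1^{-3}\Theta$ and hence
$M=0$, contrary to (\ref{eq:real}). So $\pi$ divides a nonzero number of norm
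$e^{O(L)}$ that depends only on $y_1$ and $\gE$. By (\ref{eq:pool}) this has
probability at most $W^{-ni/2}\le\N\gE^{-1/50}$.\qed

\noindent
{\em Proof of the theorem\/}: Let $\mathcal E$ be the event that $\WW$ holds and
$m\equiv1$ modulo each prime of $\QQ$. These primes all divide $y$, so
(\ref{eq:mmod}) and Lemma 5 give
\[
 \Pr(\mathcal E)\sim\Delta_0,\qquad\text{where }
 \Delta_0=\eta^n\prod_{p\in\QQ}\N p^{-1}\ge\exp(-O(L^{1-\eps})).
\]
For $\gn\in\NN$, let $\mathcal E_\gn$ be the event that $\mathcal E$ holds, that
$m$ is a square at each prime dividing $\gn_0\gn$, and that $m$ has no prime
factor of norm at most $V$.

Fix $y$ and a prime $\gl\notin S$, so that $\N\gl\ge11$. By (\ref{eq:mmod}), at
most three classes $j\bmod\gl$ make $m\equiv0$. By Hasse's bound for elliptic
curves, at least $(\N\gl-3-2\sqrt{\N\gl})/2\ge\N\gl/20$ classes make $m$ a
nonzero square. (When $\gl\mid y$ or $\gl\mid\nu-y^3$, the number is exactly
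$(\N\gl-1)/2$.)

Sieve $m$ by the primes of norm at most $V$ that lie outside $S'$ and do not
divide $\gn$. Use inclusion--exclusion, truncated to products of fewer than $2r$
primes, where $r=\lceil(\log L)^2\rceil$; this gives a lower bound. There are at
most $\exp(L^{1-\eps/3})$ terms. Lemma 5 applies to each, with $q$ the norm of
its modulus, and the total error is negligible. For each $y$, the truncated sum
of the local densities is at least
\[
 \prod_\gl\Bigl(1-\frac3{\N\gl}\Bigr)
 -\frac1{(2r)!}\Bigl(\sum_\gl\frac3{\N\gl}\Bigr)^{2r}\gg L^{-3}.
\]
Hence
\[
 \Pr(\mathcal E_\gn)\gg\Delta_0\,20^{-\omega(\gn_0\gn)}L^{-3}
 \ge\Delta_0R^{-o(1)}.
\]

Sum this over $\gn$. The outcomes at which fewer than $R^{1-8\beta}$ of the
$\mathcal E_\gn$ hold contribute at most
$2\Delta_0R^{1-8\beta}\le2\Delta_0|\NN|R^{-\beta}$. So with probability at least
$\Delta_0R^{-o(1)}$, at least $R^{1-8\beta}$ of these events hold. On the other
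hand, by Lemmas 4(i) and 6, the probability that $\WW$ holds and $m$ has an
exceptional divisor is
\[
 \ll\exp(L^{1-\eps})V^{-1/100}=o(\Delta_0/R).
\]
With probability at least $e^{-o(L)}$, therefore, $m$ satisfies all the
conditions of Lemma~4(ii). Lemma 3 then solves (\ref{eq:norm}), and
(\ref{eq:six}) expresses $\nu$ as a sum of six totally positive cubes. The last
root $x$ is as small as claimed, by (\ref{eq:small}).

By (\ref{eq:pool}), each value of $y$ has probability at most
\[
 (\kappa/|\PP|)^\kappa\le\exp\bigl(-(1-5\beta)L/3+o(L)\bigr).
\]
So at least $e^{(1/3-\delta)L}$ values of $y$ succeed. The ordered
representation determines $yu$, $yv$ and $yw$, hence $y^3$, and hence $y$ because
$K$ has a real place. The representations are therefore distinct, and the theorem
is proved.\qed

\noindent
{\em Remark\/}: Each unpaired cube in (\ref{eq:six}) has its own task, and this
is where the method stops short of five cubes. Without $x^3$ we would need $\nu$
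itself to have a divisor near $\nu^{1/3}$. Without $(yw)^3$ the forms attached to
one $m$ would be indexed by a curve $u^3+v^3=\text{constant}$, which has genus one
and far too few points for Lemma 2.

\end{document}
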